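\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Xo}{X^\circ}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\done}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\begin{document}

\begin{center}
{\Large\bf The K\"ahler-Ricci flow through flips\\[3pt] and divisorial contractions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The K\"ahler-Ricci flow on a compact K\"ahler manifold is shown to pass through any volume non-collapsing finite time singularity continuously in the Gromov-Hausdorff topology. From both sides of the singular time, the distance functions converge uniformly to the length distance of the limiting K\"ahler metric on its regular set. The completion of this set is homeomorphic to the base of the contraction. This proves the continuity of the surgery conjectured by Song and Tian, at the first singular time, in all dimensions. No symmetry is assumed, and the variety produced by the surgery may be singular.
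\end{abstract}

\section{Introduction}

In K\"ahler geometry, bounds for the Green's function do not require a lower bound for the Ricci curvature. Guo, Phong and Sturm \cite{GPS} showed that this hypothesis in the theorem of Cheng and Li can be replaced by integral conditions on the volume form. Their method has since produced uniform diameter bounds and Sobolev inequalities \cite{GPSS1,GPSS2,GPSS3,GT}, and hence Gromov-Hausdorff precompactness, for degenerating families of K\"ahler metrics. However, these estimates bound distances only from above. They do not identify the limit space, which may contain shortcuts through the set where the metrics degenerate.

Identifying such limits is a central problem in the analytic minimal model program. Song and Tian \cite{ST} continued the K\"ahler-Ricci flow through flips and divisorial contractions as a flow of currents. They conjectured that this surgery is continuous in the Gromov-Hausdorff topology, the space at the singular time being the completion of the regular set. Song and Weinkove \cite{SW1,SW2} proved the continuity for surfaces, and for certain contractions of divisors to points. Some families of flips were treated by Song and Yuan \cite{SY} and by Song \cite{So}. All these proofs use an explicit model of the contraction. The goal of this paper is to treat an arbitrary non-collapsing singularity of a smooth flow.

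\medskip
Here is the precise setting. Let $(X,\omega_X)$ be a connected compact K\"ahler manifold of dimension $n$, and let
\begin{equation}\label{krf}
\partial_t\omega=-\Ric(\omega),\qquad \omega(0)=\omega_X,\qquad 0\le t<T,
\end{equation}
be the maximal solution. We assume throughout that $T<\infty$ and that the volume does not tend to zero. That is, $\alpha^n>0$, where $\alpha=[\omega_X]-2\pi Tc_1(X)$. We recall three known facts.

\smallskip
(a) There is a projective bimeromorphic map $\pi:X\to Y$ with connected fibers onto a normal compact K\"ahler space $(Y,\omega_Y)$, such that $\chi=\pi^*\omega_Y\in\alpha$. For rational classes this is the base point free theorem. In general it is due to Hacon and Xie \cite{HX}. Let $\Xo$ be the complement of the exceptional locus of $\pi$. As $t\uparrow T$, $\omega(t)$ converges in $C^\infty_{loc}(\Xo)$ to a K\"ahler metric $\omega_T=\chi+\ddb\vp_T$ \cite{TZ,CT}. The potential $\vp_T$ is a continuous function on $Y$ (see Lemma \ref{holder}).

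\smallskip
(b) The relative canonical model $X^+={\rm Proj}_Y\bigoplus_m\pi_*{\cal O}(mK_X)$ exists \cite{BCHM,Fu}. It has canonical singularities, contains $\Xo$ as a Zariski open set, and $K_{X^+}$ is ample over $Y$. On a common resolution, the pull-back of $K_X$ minus that of $K_{X^+}$ is effective. If $\pi$ is an extremal divisorial contraction, then $X^+=Y$. If $\pi$ is small, then $X^+$ is its flip. We fix the volume form $\Omega$ on $X^+_{reg}$ defined by a smooth metric on $K_{X^+}$, and $a>0$, so that
$$\theta=\ddb\log\Omega\qquad\hbox{makes}\qquad \omega_+=\chi+a\theta$$
a K\"ahler form on $X^+$.

\smallskip
(c) The flow continues on $X^+$ \cite{ST,BG}. More precisely, for $0\le s\le a/2$ there is a unique bounded function $\vp^+$, continuous on $\Xo\times[0,a/2]$ and smooth on $X^+_{reg}$ for $s>0$, such that $\omega(T+s)=\chi+s\theta+\ddb\vp^+$ is a K\"ahler metric there and
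\begin{equation}\label{weak}
\omega(T+s)^n=e^{\partial_s\vp^+}\Omega,\qquad \vp^+(0)=\vp_T.
\end{equation}

Thus $\omega(t)$ is a K\"ahler metric on $\Xo$ for all $t$ near $T$. We write $d_t$ for its length distance on $\Xo$. For $t\ne T$ this is the restriction of the distance of $X$, or of $X^+_{reg}$, since only a proper analytic subset has been removed. The distance $d_T$ is defined using curves in $\Xo$ alone.

Our first theorem says that no shortcut forms as the singularity develops.

\begin{theorem}\label{left}
As $t\uparrow T$, $d_t\to d_T$ uniformly on $\Xo\times\Xo$. The map $\pi$ extends to a homeomorphism from the completion of $(\Xo,d_T)$ onto $Y$.
\end{theorem}

The second says that the surgery does not create one.

\begin{theorem}\label{right}
As $t\downarrow T$, $d_t\to d_T$ uniformly on $\Xo\times\Xo$.
\end{theorem}

Together they give the main result.

\begin{theorem}\label{main}
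Let $M_t$ be $(X,\omega(t))$ for $t<T$, the completion $(Y,d_T)$ of $(\Xo,\omega_T)$ for $t=T$, and the completion of $(X^+_{reg},\omega(t))$ for $t>T$ close to $T$. Equip $M_t$ with the measure $\omega(t)^n$. Then each $M_t$ is compact, and $t\mapsto M_t$ is continuous at $T$ in the measured Gromov-Hausdorff topology.
\end{theorem}

The limit from the left has been studied recently. Li and Zhang \cite{LZ} and Zhang and Zhang \cite{ZZ} showed that it is unique. Jian and Song proved the Type I bound for the scalar curvature \cite{JS1}, which we use, and for the diameters of the fibers of $\pi$ \cite{JS2}. We therefore claim no novelty for the existence or the topology of this limit. The new point in Theorem \ref{left} is that its distance is the {\em intrinsic} distance of $\omega_T$. This is what allows it to be matched with the limit from the right, which to our knowledge had been identified only for special contractions.

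Theorem \ref{main} is not the whole conjecture of Song and Tian. The incoming flow has to be smooth, so the theorem can be iterated only while the varieties remain smooth. Also, when $X^+$ is singular we do not prove that $M_t$ is homeomorphic to $X^+$ for $t>T$.

\medskip
The two sides require different arguments. For $t<T$, we regularize an $\omega_T$-Lipschitz function by the heat flow. The K\"ahler condition bounds the average of $\tr_{\omega(t)}\omega_T$ against any conjugate heat kernel, and this excludes shortcuts up to a constant factor. The factor becomes $1$ because the flow almost splits along a minimizing geodesic. Almost splitting functions go back to Cheeger and Colding, and were developed for Ricci flows and K\"ahler-Ricci flows in \cite{Ba2,HJ}.

For $t>T$, we need the heat flow to preserve Lipschitz constants. On a resolution of $X^+$, the discrepancy divisor enters the Bochner formula with the wrong sign. We discretize time, as in the Ricci iteration of Rubinstein \cite{Ru}. Each step then has bounded Laplacian, and the K\"ahler identity $\int|\ddb u|^2=\int(\Delta u)^2$ allows the bad term to be discarded. Approximations whose negative Ricci curvature is small in an integral sense also appear in the study of singular K\"ahler-Einstein metrics, see e.g.\ \cite{Sz,GSS}. The upper bound for distances comes from the Green's function theory begun in \cite{GPS}.

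\section{Proof of Theorem \ref{left}}

A constant is called {\em uniform} if it depends only on $(X,\omega_X)$ and on fixed auxiliary choices. The letters $C,c$ denote such constants. We attach to $\omega(t)$ the Riemannian metric $g_t=2\omega(t)(\cdot,J\cdot)$. Then $\partial_tg=-2\Ric(g)$, and
$$\Delta u=\tr_\omega\ddb u,\qquad |\nabla u|^2=\tr_\omega(i\partial u\wedge\bar\partial u),\qquad R=\tr_\omega\Ric(\omega).$$
In particular, $|\nabla u|\le1$ means $i\partial u\wedge\bar\partial u\le\omega$.

Choose a volume form $\Omega_X$ with $\ddb\log\Omega_X=(\chi-\omega_X)/T$. Then
$$\omega(t)=\chi+\frac{T-t}{T}(\omega_X-\chi)+\ddb\vp,\qquad \dot\vp=\log\frac{\omega(t)^n}{\Omega_X},\qquad\vp(0)=0.$$
The maximum principle and the parabolic Schwarz lemma give the standard bounds
\begin{equation}\label{basic}
|\vp|\le C,\qquad \omega(t)^n\le C\Omega_X,\qquad \omega(t)\ge c\chi,\qquad R\ge -C.
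\end{equation}
The theorem of Jian and Song \cite{JS1} states that
\begin{equation}\label{typeI}
R\le \frac{C}{T-t}.
\end{equation}

We begin with a consequence of these bounds. The passage from potentials to distances is an argument of Y.~Li \cite{Li}.

\begin{lemma}\label{holder}
As $t\uparrow T$, $\vp(t)$ converges uniformly to a function $\vp_T$ which descends to a continuous function on $Y$. The distances $d_t$, $t<T$, are bounded and equicontinuous on $X\times X$. Any subsequential limit $d$ as $t\uparrow T$ satisfies $d(x,y)=0$ if and only if $\pi(x)=\pi(y)$.
\end{lemma}

\pf Put $\tau=T-t$. Since $\ddot\vp=-R$, we have $|\dot\vp|\le C(1+|\log\tau|)$, and so $|\vp(t)-\vp_T|\le C\sqrt\tau$. Combine Yau's inequality $(\partial_t-\Delta)\log\tr_{\omega_X}\omega\le A\tr_\omega\omega_X$ with $(\partial_t-\Delta)(T\dot\vp)=\tr_\omega(\chi-\omega_X)$. By (\ref{basic}),
$$(\partial_t-\Delta)(\log\tr_{\omega_X}\omega+AT\dot\vp)\le C.$$
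Hence $\tr_{\omega_X}\omega\le C\tau^{-N}$ for some $N\ge1$, and so $|\nabla\vp|_{\omega_X}\le C\tau^{-N}$. For two points at small $\omega_X$-distance $r$, compare $\vp(t)$ with $\vp(t')$, where $t'=\min(t,T-r^{1/2N})$. This bounds $\vp(t)$ in $C^\gamma(X,\omega_X)$, with $\gamma=1/4N$.

Integrating by parts against a cut-off function gives $\int_{B_r}\tr_{\omega_X}\omega(t)\le Cr^{2n-2+\gamma}$ on $\omega_X$-balls. Since $|\nabla d_t(x,\cdot)|^2_{\omega_X}\le\tr_{\omega_X}\omega(t)$, Morrey's lemma yields $d_t\le Cd_0^{\gamma/2}$.

The function $\vp_T$ is plurisubharmonic on each fiber of $\pi$, hence constant there. So $\omega(t)\to0$ weakly on any holomorphic disc contained in a fiber. On such a disc the Dirichlet energy of $d_t(x,\cdot)$ tends to $0$ locally, and $d(x,\cdot)$ is constant. It is then constant on the regular part of each component of the fiber, and so on the whole connected fiber. The converse follows from $\omega(t)\ge c\chi$. \done

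For $p\in X$ and $s<t<T$, let
$$d\nu_s=d\nu_{p,t;s}=K(p,t;\cdot,s)\,dV_s=(4\pi(t-s))^{-n}e^{-f}dV_s$$
be the conjugate heat kernel measure. It is a probability measure, and $\frac d{ds}\int v\,d\nu_s=\int(\partial_s-\Delta)v\,d\nu_s$. If $v$ solves the heat equation, then $(\partial_t-\Delta)|\nabla v|^2=-2|\nabla^2v|^2$. For data in $W^{1,2}$ at time $s$ this gives
\begin{equation}\label{grad}
|\nabla v|^2(p,t)+2\int_s^t\!\!\int|\nabla^2v|^2d\nu_r\,dr\le\int|\nabla v|^2d\nu_s .
\end{equation}

From here to the end of Lemma \ref{split}, we fix a small $\sigma>0$ and replace $g_t$ by $\sigma^{-1}g_{T+\sigma t}$. The singular time is then $0$, and $|R|\le C/|t|$. We still write $g_T,\omega_T$ for the rescaled limit. Let $r_{\rm Rm}(q,r)$ be the supremum of the $\rho$ such that $|{\rm Rm}|\le\rho^{-2}$ on the $g_r$-ball $B_r(q,\rho)$ at time $r$.

We use the following known consequences of (\ref{typeI}) and Perelman's entropy bound. Given $0<\delta\le1/4$ and $A\ge1$, there are $C',c'>0$, independent of $\sigma$, such that for all $p\in X$, $t\in[-\delta/2,0)$ and $r,r'\in[-2,-\delta]$:

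\smallskip
(i) $K(p,t;\cdot,r)\le C'$ on $X$, and $K(p,t;\cdot,r)\ge c'$ on $B_r(p,A)$. Moreover $\nu_s(X\setminus B_s(p,A))\le C/A$ for $s\in[-1,-\frac12]$, with $C$ uniform. These follow from the two-sided Gaussian bounds (\cite{BZ,Ha}, see \cite[\S1.2]{ZZ}) and Gaussian concentration \cite{HN}.

(ii) $B_r(p,A)\subset B_{r'}(p,C')$ and $dV_r\le C'dV_{r'}$ \cite[Theorem 1.1]{BZ}.

(iii) ${\rm Vol}_r\{q\in B_r(p,A):r_{\rm Rm}(q,r)<\rho\}\le C'\rho^3$ for all $\rho>0$ \cite[Theorem 1.7]{Ba1}.

(iv) If $r_{\rm Rm}(q,r)\ge\rho$ and $\rho\le c'$, then $|{\rm Rm}|\le C'\rho^{-2}$ on $B_r(q,c'\rho)\times[r-(c'\rho)^2,r]$. This is backward pseudolocality \cite[Theorem 1.5]{BZ}.

\smallskip
Let $I=[-1,-\frac12]$, and let $dP=2\,d\nu_{p,t;s}\,ds$, a probability measure on $X\times I$. Integrals involving $\omega_T$ are taken over $\Xo\times I$. The next lemma is the main estimate of this section.

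\begin{lemma}\label{split}
For all $p\in X$ and $t\in[-\frac14,0)$ we have
\begin{equation}\label{trace}
\int\tr_{\omega(s)}\omega_T\,dP\le C.
\end{equation}
Moreover, for each $\ep>0$ there is $\eta>0$, independent of $\sigma$ and $p$, with the following property. Suppose that $t\in[-\eta,0)$, and that $b$ solves the heat equation on $X\times(-2,0)$ with
$$|\nabla b|\le1,\qquad \int_{-2}^t\!\int|\nabla^2b|^2d\nu_r\,dr\le\eta.$$
Then $\int g_T(\nabla b,\nabla b)\,dP\le1+\ep$.
\end{lemma}

\pf The proof has three steps. We write $\|\cdot\|_k$ for the norm of $L^k(P)$.

\step1 Perelman's entropy formula \cite{Pe} bounds $\|\Ric+\nabla^2f-\frac{g}{2(t-s)}\|_2$ uniformly. The identity $\frac d{ds}\int R\,d\nu_s=2\int|\Ric|^2d\nu_s$ bounds $\|\Ric\|_2$. Integration by parts gives
$$\int|\nabla f|^4d\nu_s=\int\big(|\nabla f|^2\Delta f+2\nabla^2f(\nabla f,\nabla f)\big)d\nu_s.$$
Therefore
\begin{equation}\label{f}
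\|\nabla^2f\|_2+\|\nabla f\|_4\le C.
\end{equation}
For $s\in I$ and $0<\delta\le1/4$, put $\psi^\delta=\int_s^{-\delta}\log(\omega(r)^n/\omega(s)^n)\,dr$. Integrating the flow equation gives
\begin{equation}\label{psi}
\omega(-\delta)=\omega(s)-(|s|-\delta)\Ric(\omega(s))+\ddb\psi^\delta .
\end{equation}
Since $|R|\le C/|r|$, we have $|\psi^\delta|\le C$, and $|\psi^{\delta'}-\psi^\delta|\le C\sqrt\delta$ for $\delta'<\delta$.

The trace of (\ref{psi}) shows that $\Delta\psi^\delta\ge-C$. By (\ref{f}),
$$\int\Delta\psi^\delta dP=\int\psi^\delta(|\nabla f|^2-\Delta f)\,dP\le C.$$
Thus $\|\Delta\psi^\delta\|_1\le C$, and (\ref{trace}) follows from (\ref{psi}) and Fatou's lemma. For any smooth $h$, integration by parts gives $\|\nabla h\|_2^2\le2\|h\|_\infty\|\Delta h\|_1+\|h\|_\infty^2\|\nabla f\|_2^2$. Hence
\begin{equation}\label{dpsi}
\|\nabla\psi^\delta\|_2\le C,\qquad\|\nabla(\psi^{\delta'}-\psi^\delta)\|_2\le C\delta^{1/4}.
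\end{equation}

\step2 Let $V=\nabla b$, and let $Z$ range over $V$ and $JV$. Then $|Z|\le1$ and $\|\nabla Z\|_2\le\sqrt{2\eta}$. By (\ref{psi}),
$$g_{-\delta'}(V,V)=|V|^2-2(|s|-\delta')\Ric(V,V)+\sum_Z\nabla^2\psi^{\delta'}(Z,Z).$$
We integrate by parts, using $\Ric(V)=\dv\nabla^2b-\nabla\Delta b$:
\begin{align*}
\int\Ric(V,V)\,dP&=\int\Big((\Delta b)^2-|\nabla^2b|^2+\nabla^2b(V,\nabla f)-(\Delta b)Vf\Big)dP,\\
\int\nabla^2\psi^{\delta'}(Z,Z)\,dP&=\int\Big((Z\psi^{\delta'})(Zf)-\langle\nabla\psi^{\delta'},\nabla_ZZ+(\dv Z)Z\rangle\Big)dP.
\end{align*}
Apply (\ref{f}) and (\ref{dpsi}), and let $\delta'\to0$. For $\eta\le1$, Fatou's lemma gives
\begin{equation}\label{reduce}
\int g_T(V,V)\,dP\le1+C\sqrt\eta+C\delta^{1/4}+C\sum_Z\|Z\psi^\delta\|_{4/3}.
\end{equation}
Fix $\delta$ with $C\delta^{1/4}\le\ep/2$. Since $\|Z\psi^\delta\|_2\le C$, it remains to show that $Z\psi^\delta\to0$ in $P$-measure as $\eta\to0$, uniformly in $\sigma,p,t$ and $b$.

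\step3 Fix $A$ large, and then $\rho$ small. Consider those times $r_j=-\delta-j(c'\rho)^2/2$ which lie in $[-1,-\delta]$. Call $(q,s)\in X\times I$ {\em good} if $q\in B_s(p,A)$ and $r_{\rm Rm}(q,r_j)\ge\rho$ for all $j$. There are $O(\rho^{-2})$ such times. By (i), (ii) and (iii), the points which are not good have $P$-measure at most $C/A+C(A,\delta)\rho$. This is as small as we wish.

Let $(q,s)$ be good. Below, $o(1)$ refers to $\eta\to0$ with $\delta,A,\rho$ fixed. By (iv) and non-collapsing, the flow has bounded geometry on each cylinder $B_{r_j}(q,c'\rho)\times[r_j-(c'\rho)^2,r_j]$. By (i) and (ii), the heat kernel is bounded below there, so the integral of $|\nabla^2b|^2$ over the cylinder is $o(1)$. Shi's estimates and interior parabolic estimates bound all derivatives of ${\rm Rm}$ and of $\nabla b$ on smaller cylinders. By interpolation,
$$|\nabla^2b|+|\nabla^3b|+|\nabla^4b|=o(1)\quad\hbox{on }\{q\}\times[-1,-\delta].$$
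Thus $\Ric(V)$, $\Ric(JV)=J\Ric(V)$ and their first derivatives are $o(1)$ along this line. It follows that, along the line,
$$\partial_rV=2\Ric(V)+\nabla\Delta b=o(1),\qquad ZR=2\dv(\Ric(Z))-2\langle\Ric,\nabla Z\rangle=o(1).$$
The metrics $g_r$ at $q$ are uniformly equivalent, and $|\nabla R|$ is bounded there. So the vector $Z(q,s)$ applied to $R(\cdot,r)$ is $o(1)$ for all $r\in[s,-\delta]$. Since $\psi^\delta=-\int_s^{-\delta}\int_s^rR(\cdot,r')\,dr'dr$, we get $Z\psi^\delta(q,s)=o(1)$. \done

\noindent{\em Proof of Theorem \ref{left}. } We return to the original scale. Fix $x,y\in\Xo$, and let $\ell=\limsup_{t\uparrow T}d_t(x,y)$. The smooth convergence on $\Xo$ gives $\ell\le d_T(x,y)$. It also bounds the Laplacian of a fixed cut-off function near $x$. So for each neighborhood $U$ of $x$,
\begin{equation}\label{conc}
\nu_{x,t;s}(U)\ge1-C_U(T-s),\qquad s<t<T,
\end{equation}
and likewise at $y$.

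Choose $\sigma_j\to0$ with $d_{T-2\sigma_j}(x,y)\to\ell$. Let $b_j$ solve the heat equation with data $d_{T-2\sigma_j}(x,\cdot)$ at time $T-2\sigma_j$. Then $|\nabla b_j|\le1$. By (\ref{conc}) and Lemma \ref{holder}, $b_j(y,t)-b_j(x,t)\to\ell$ uniformly in $t\in(T-2\sigma_j,T)$. In particular $d_t(x,y)\to\ell$ as $t\uparrow T$.

Let $t_j=T-\sigma_j^2$, and let $\gamma_j:[0,L_j]\to X$ be a unit speed minimizing $g_{t_j}$-geodesic from $x$ to $y$. The function $e_j=1-\langle\nabla b_j(\cdot,t_j),\gamma_j'\rangle$ is nonnegative, and
\begin{equation}\label{excess}
\int_0^{L_j}e_j\longrightarrow0.
\end{equation}
For the kernel based at $(\gamma_j(l),t_j)$, (\ref{grad}) gives the scale invariant bound
\begin{equation}\label{hess}
\int_{T-2\sigma_j}^{t_j}\!\int|\nabla^2b_j|^2d\nu_r\,dr\le e_j(l).
\end{equation}
We denote by $P_l$ the measure $P$ for this base point and the scale $\sigma_j$.

Now let $u=\min(d_T(x,\cdot),d_T(x,y))$ on $\Xo$. We have $|\nabla u|^2_{g_s}\le\tr_{\omega(s)}\omega_T$, which is integrable. Analytic sets are removable for $W^{1,2}$, so $u\in W^{1,2}(X)$. Let $u^s$ solve the heat equation with data $u$ at time $s$. For $\lambda>0$, apply (\ref{grad}) to $b_j+\lambda u^s$ at $(\gamma_j(l),t_j)$:
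\begin{align*}
1-e_j+\lambda\langle\nabla u^s,\gamma_j'\rangle&\le\frac12+\frac12|\nabla(b_j+\lambda u^s)|^2\\
&\le1+\lambda\int\langle\nabla u,\nabla b_j\rangle\,d\nu_s+\frac{\lambda^2}2\int|\nabla u|^2d\nu_s.
\end{align*}
Since $u$ is $1$-Lipschitz for $g_T$, we have $\langle\nabla u,\nabla b_j\rangle=du(\nabla b_j)\le\frac12+\frac12g_T(\nabla b_j,\nabla b_j)$. Let $m_j$ be the average of $u^s(\cdot,t_j)$ over $s\in[T-\sigma_j,T-\sigma_j/2]$. By (\ref{trace}),
$$\frac d{dl}m_j(\gamma_j(l))\le\frac12+\frac12\int g_T(\nabla b_j,\nabla b_j)\,dP_l+C\lambda+\frac{e_j(l)}\lambda .$$

By (\ref{trace}) again, the integral on the right is uniformly bounded. By Lemma \ref{split} and (\ref{hess}), it is at most $1+\ep$ when $j$ is large and $e_j(l)\le\eta$. By (\ref{excess}), the measure of the remaining $l$ tends to $0$. Finally, (\ref{conc}) gives $m_j(y)-m_j(x)\to u(y)-u(x)=d_T(x,y)$. Integrating in $l$ and letting $j\to\infty$, we obtain
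$$d_T(x,y)\le(1+\ep+C\lambda)\,\ell .$$
Hence $\ell=d_T(x,y)$.

By Lemma \ref{holder}, $d_t$ therefore converges uniformly on $X\times X$ to a continuous extension of $d_T$, and this extension descends to a continuous distance on $Y$. As $Y$ is compact, this distance defines its topology. As $\Xo$ is dense in $Y$, $(Y,d_T)$ is the completion of $(\Xo,d_T)$. \done

\section{Proof of Theorem \ref{right}}

We write $\omega^+(s)=\omega(T+s)$ and $d^+_s=d_{T+s}$. Let $(W,\omega_W)$ be a compact K\"ahler manifold resolving the graph of $X\dashrightarrow X^+$, isomorphically over $\Xo$. All forms are pulled back to $W$, and $\Xo$ is viewed as a subset of $W$.

By (b), $E=K_W-K_{X^+}$ is an effective ${\bf Q}$-divisor, exceptional over $X^+$, and $E\ge K_W-K_X$. Let $S$ be a section defining an integral multiple $mE$, and fix a smooth metric on its line bundle. Then $\Omega=|S|^{2/m}\Omega_W$ for a smooth positive volume form $\Omega_W$, and
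\begin{equation}\label{forms}
c\,\omega_+^n\le\Omega\le C\Omega_X\le C\omega_W^n .
\end{equation}
The first inequality holds because, in a local embedding of $X^+$, powers of ambient holomorphic $n$-forms restrict to holomorphic pluricanonical sections.

The null locus of $[\chi]$ on $W$ is $W\setminus\Xo$. By \cite{CT} there is a quasi-plurisubharmonic function $\varrho\le0$, smooth on $\Xo$ and tending to $-\infty$ along $W\setminus\Xo$, such that
\begin{equation}\label{tsuji}
\tfrac12\chi+\ddb\varrho\ge c\,\omega_W .
\end{equation}
Note also that $\chi+s\theta\ge\chi/2$ for $0\le s\le a/2$.

\subsection{The discrete flow}

For small $\ep,h>0$, put $s_k=kh$ and
$$\Omega_\ep=(|S|^2+\ep^m)^{1/m}\Omega_W,\qquad\beta=T^{-1}(\omega_X-\chi)+\omega_W,\qquad\vp_0=\vp(T-\ep).$$
For $s_k\le a/2$, we define smooth K\"ahler metrics $\omega_k=\chi+s_k\theta+\ep\beta+\ddb\vp_k$ on $W$ by
\begin{equation}\label{scheme}
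\omega_k^n=e^{D_k}\Omega_\ep,\qquad D_k=\frac{\vp_k-\vp_{k-1}}h,\qquad k\ge1.
\end{equation}
The classes are K\"ahler, so these equations are solvable by the Aubin-Yau theorem. The initial metric is $\omega_0=\omega(T-\ep)+\ep\omega_W\ge c\chi+\ep\omega_W$. For a sequence of functions $w_k$, set
$${\cal L}_kw=\frac{w_k-w_{k-1}}h-\Delta_{\omega_k}w_k .$$
If ${\cal L}_kw\le0$, then $\max w_k\le\max w_{k-1}$. Uniform constants do not depend on $\ep,h$ or $k$.

\begin{lemma}\label{barrier}
There is a uniform $\bar s>0$ such that the following hold for $s_k\le\bar s$.

{\rm(i)} $|\vp_k|\le C$, and there are functions $B_k\ge0$ with $B_0=0$ and ${\cal L}_kB\ge c\tr_{\omega_k}\chi$.

{\rm(ii)} For each $\delta>0$, we have $B_k+|\vp_k-\vp_T|\le\delta$ on $W$ when $s_k$ and $\ep$ are small enough, depending only on $\delta$.

{\rm(iii)} $s_kD_k\le\vp_k-\vp_0+ns_k$.
\end{lemma}

\pf Solve $\kappa^n=c_\ep\Omega_\ep$ for a K\"ahler metric $\kappa=\omega_++\ep\omega_W+\ddb v$ with $\sup v=0$. Here $c\le c_\ep\le C$. The uniform $L^\infty$ estimate for big semipositive classes \cite{EGZ,DP} gives $|v|\le C$. Let $\Lambda(s)=ns\log s-Ls$ and
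$$B_k=\vp_k-\vp_0-\frac{s_k}av-\Lambda(s_k).$$
If $\bar s$ is small, the arithmetic-geometric mean inequality gives
$$-\Delta_{\omega_k}B_k=\tr_{\omega_k}\Big(\omega_0-\frac{s_k}a(\chi+\ep\omega_W)+\frac{s_k}a\kappa\Big)-n\ge c\tr_{\omega_k}\chi+cs_ke^{-D_k/n}-n.$$
As $\Lambda$ is convex, $(B_k-B_{k-1})/h\ge D_k-C-\Lambda'(s_k)$. Moreover $D+cse^{-D/n}\ge n\log s-C$ for every real $D$. Thus ${\cal L}_kB\ge c\tr_{\omega_k}\chi$ for a large uniform $L$, and so $B_k\ge0$. This also bounds $\vp_k$ from below.

For the upper bound, take a smooth function $\rho$ on $Y$ with $|\rho-\vp_T|\le\delta$. At a maximum point of $\vp_k-\rho$ we have $\omega_k\le C_\delta(\omega_++\ep\omega_W)$. By (\ref{forms}), $(\omega_++\ep\omega_W)^n\le C\Omega_\ep$, so $D_k\le C_\delta$ at that point. By induction, $\vp_k-\rho\le\max(\vp_0-\rho)+C_\delta s_k$. Since $\vp_0\to\vp_T$ uniformly as $\ep\to0$, this proves (i) and (ii).

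Finally let $Q_k=s_kD_k-\vp_k+\vp_0$. Then $Q_1=0$, and
$$Q_{k+1}-Q_k=s_k(D_{k+1}-D_k),\qquad\ddb Q_{k+1}=k\omega_{k+1}-(k+1)\omega_k+\omega_0.$$
At a maximum point of $Q_{k+1}$ we get $D_{k+1}-D_k\le n\log(1+1/k)$. Hence $\max Q_{k+1}\le\max Q_k+nh$, which proves (iii). \done

The next lemma combines Tsuji's barrier argument \cite{Ts} with the usual convergence proof for monotone schemes.

\begin{lemma}\label{converge}
Fix $s\in(0,\bar s]$ and let $h=s/N$. As $N\to\infty$ and $\ep\to0$ in any manner, $\vp_N\to\vp^+(s)$ locally uniformly on $\Xo$.
\end{lemma}

\pf Fix $\lambda\in(0,1)$, and consider on $\Xo$ the functions
$$\Psi_k=(1-\lambda)\vp_k+\lambda\varrho-\vp^+(s_k),\qquad\Psi'_k=(1-\lambda)\vp^+(s_k)+\lambda\varrho-\vp_k.$$
They attain their maxima in a compact set $K_\lambda\subset\Xo$ which is independent of $\ep,h,k$. By Lemma \ref{barrier}(ii), there is $s_*>0$ such that both maxima are at most $C\lambda$ when $s_k\le2s_*$ and $\ep$ is small.

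Let $s_k>2s_*$, and take $\ep,h$ small depending on $\lambda$ and $s_*$. At a maximum point of $\Psi_k$, (\ref{tsuji}) gives $\omega^+(s_k)\ge(1-\lambda)\omega_k+c\lambda\omega_W$. By the concavity of $\log\det$ and $\Omega\le\Omega_\ep\le C\omega_W^n$,
$$\partial_s\vp^+\ge(1-\lambda)D_k-C\lambda$$
at that point. In the same way, at a maximum point of $\Psi'_k$,
$$D_k\ge(1-\lambda)\big(\partial_s\vp^++\log(\Omega/\Omega_\ep)\big)-C\lambda.$$
On $K_\lambda\times[s_*,\bar s]$, the difference quotients of $\vp^+$ converge uniformly to $\partial_s\vp^+$, and $\Omega/\Omega_\ep\to1$. So each maximum increases by at most $C\lambda h$ from step $k-1$ to step $k$. We conclude that $|\vp_N-\vp^+(s)|\le\lambda(C+|\varrho|)$ for small $\ep,h$. \done

\subsection{The gradient estimate}

\begin{lemma}\label{lip}
Fix $h$. For each small $\ep$, let $u_0$ be a smooth function on $W$ with $|u_0|\le C$ and $|\nabla u_0|_{\omega_0}\le1$. Define $u_k$ by ${\cal L}_ku=0$, and let $H_k=|\nabla u_k|^2_{\omega_k}$. Then for each $k$ with $s_k\le\bar s$,
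$$\int_W(H_k-1)_+\,\Omega_\ep\longrightarrow0\qquad\hbox{as }\ep\to0.$$
\end{lemma}

\pf We argue by induction on $k$, the case $k=0$ being the hypothesis. In this proof constants may depend on $h$, and $o(1)$ refers to $\ep\to0$. We write $\omega,u,H$ for step $k$, and $\omega',u',H'$ for step $k-1$. Functions are integrated against $\omega^n$, which is comparable to $\Omega_\ep$ by Lemma \ref{barrier}(i). By the maximum principle, $u$ and $\Delta u=(u-u')/h$ are bounded.

\step1 Write $\ddb\log\Omega_\ep=\theta+\theta_\ep$. The form $\theta_\ep$ represents $2\pi c_1(E)$, and a direct calculation gives
$$\Theta:=\theta_\ep+C\frac{\ep^m}{|S|^2+\ep^m}\,\omega_W\ge0.$$
By (\ref{scheme}),
\begin{equation}\label{ricci}
h\Ric(\omega)=\omega'-\omega-h\theta_\ep\ge\omega'-\omega-h\Theta.
\end{equation}
We claim that $\int\tr_\omega\Theta=o(1)$. Indeed, $[\omega]$ differs by $\ep[\beta]$ from a class pulled back from $X^+$. Since $E$ is exceptional, $\int\theta_\ep\wedge\omega^{n-1}=O(\ep)$. Next, $|\vp_k|\le C$, so the Chern-Levine-Nirenberg inequality bounds $\int|\log|S||\,\omega_W\wedge\omega^{n-1}$ independently of $\ep$. Hence the second term of $\Theta$ also contributes $o(1)$.

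\step2 Let $V=g^{i\bar j}u_{\bar j}\partial_i$, $A_1=|u_{ij}|$ and $A_2=|u_{i\bar j}|$, where $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$. The Bochner formula reads
$$\Delta H=A_1^2+A_2^2+2\,{\rm Re}\,V(\Delta u)+R_{i\bar j}V^i\overline{V^j}.$$
We have $h\,V(\Delta u)=H-Vu'$ and $2\,{\rm Re}\,Vu'\le H'+g'_{i\bar j}V^i\overline{V^j}$. With (\ref{ricci}), this gives
\begin{equation}\label{bochner}
H-H'\le h\Delta H-h(A_1^2+A_2^2)+hH\tr_\omega\Theta.
\end{equation}
For $M\ge1$, let
$$G(H)=H^{-1/2}(1+H/M)^{-1/2},\qquad\zeta=\min\{1,(H-1)_+\}.$$
Multiplying (\ref{bochner}) by $G\zeta$ and integrating by parts, we find
\begin{equation}\label{test}
\int G\zeta(H-H')+h\int G|\nabla\zeta|^2\le h\int\zeta\Big[-G'|\nabla H|^2-G(A_1^2+A_2^2)+GH\tr_\omega\Theta\Big].
\end{equation}
Now $GH\le\sqrt M$, and $-HG'/G=\mu$, where $\mu=\frac{M+2H}{2(M+H)}<1$. Also $|\nabla H|^2\le H(A_1+A_2)^2$, and
$$\mu(A_1+A_2)^2\le A_1^2+\frac\mu{1-\mu}A_2^2=A_1^2+A_2^2+\frac{2H}MA_2^2 .$$
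Thus $A_1$ drops out, and the bracket in (\ref{test}) is at most $2M^{-1/2}A_2^2+M^{1/2}\tr_\omega\Theta$. Since $\omega$ is K\"ahler, Stokes' theorem gives $\int A_2^2=\int(\Delta u)^2\le C$. We choose $M^{-1}=\ep+\int\tr_\omega\Theta$. By Step 1, the right side of (\ref{test}) is then at most $o(1)$.

On the left side, we have $G\zeta\le1$ and $G\zeta(H-1)\ge c\zeta^2$, and $G\ge c$ where $\nabla\zeta\ne0$. Using the induction hypothesis, we obtain
\begin{equation}\label{cap}
\int(\zeta^2+|\nabla\zeta|^2)\le C\int(H'-1)_++o(1)=o(1).
\end{equation}

\step3 It remains to exclude concentration of the energy where $H$ is large. For this we use $\zeta$ itself as a cut-off function. From $\int\zeta^2H=-\int u\zeta^2\Delta u-2\int u\zeta\langle\nabla\zeta,\nabla u\rangle$ and (\ref{cap}), we get
$$\int\zeta^2H\le2\|u\|_\infty\|\Delta u\|_\infty\int\zeta^2+4\|u\|^2_\infty\int|\nabla\zeta|^2=o(1).$$
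Since $(H-1)_+\le\zeta+\zeta^2H$, the induction is complete. \done

\begin{lemma}\label{lower}
For each $\delta>0$, we have $d^+_s\ge d_T-\delta$ on $\Xo\times\Xo$ for all small $s>0$.
\end{lemma}

\pf Fix $x\in\Xo$ and let $u=d_T(x,\cdot)$, a continuous function on $Y$. By Theorem \ref{left}, smoothing $d_{T-\ep}(x,\cdot)$ gives functions $u_0$ with $|\nabla u_0|_{\omega(T-\ep)}\le1$ which converge uniformly to $u$ as $\ep\to0$. As $\omega_0\ge\omega(T-\ep)$, Lemma \ref{lip} applies to them.

Choose a smooth function $\rho$ on $Y$ with $|\rho-u|\le\delta$, and a constant $A$ with $\pm\ddb\rho\le A\chi$. By Lemma \ref{barrier}(i), ${\cal L}_k$ is nonpositive on the sequences $\pm(u_k-\rho)-c^{-1}AB_k$. By the maximum principle and Lemma \ref{barrier}(ii), $|u_k-u|\le4\delta$ when $s_k$ and $\ep$ are small, independently of $h$.

Fix such a small $s$, and let $h=s/N$. By Lemma \ref{lip}, we can choose $\ep=\ep_N\to0$ so that $\int(H_N-1)_+\Omega\le1/N$. Let $U$ be a weak-$*$ limit of a subsequence of $u_N$ in $L^\infty$. Then $|U-u|\le4\delta$. For any smooth $(1,0)$ vector field $\xi$ we have
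$$2\,{\rm Re}\,\xi u_N-|\xi|^2_{\omega_N}-1\le(H_N-1)_+ .$$
The left side is affine in $(u_N,\omega_N)$, and $\omega_N\to\omega^+(s)$ weakly on $\Xo$ by Lemma \ref{converge}. Therefore $2\,{\rm Re}\,\xi U\le1+|\xi|^2_{\omega^+(s)}$ as distributions on $\Xo$, for every $\xi$. This means that $U$ is locally Lipschitz with $|\nabla U|_{\omega^+(s)}\le1$. Hence
$$d^+_s(y,z)\ge d_T(x,z)-d_T(x,y)-8\delta\qquad\hbox{for all }y,z\in\Xo.$$
Letting $x$ range over a finite $\delta$-net of $(\Xo,d_T)$ gives $d_s^+\ge d_T-10\delta$ for small $s$. \done

\subsection{The upper bound for distances}

We use the following Sobolev inequality, which is derived from bounds for the Green's function \cite{GPSS2,GPSS3,GT}. Let $\omega$ be a K\"ahler metric on $W$ with
$$\int\omega\wedge\omega_W^{n-1}\le A,\qquad\int\omega^n\ge A^{-1},\qquad\|\omega^n/\omega_W^n\|_{L^2(\omega_W^n)}\le A.$$
Then there are $q>1$ and $C$, depending only on $(W,\omega_W)$ and $A$, such that
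\begin{equation}\label{sob}
\Big(\int|v|^{2q}\omega^n\Big)^{1/q}\le C\int(|\nabla v|_\omega^2+v^2)\,\omega^n,\qquad v\in C^\infty(W).
\end{equation}

\begin{lemma}\label{volume}
For $0<s\le\bar s$ we have $\omega^+(s)^n\le C\Omega_X$. Moreover, there is a uniform $q>1$ such that every ball of radius $r\le1$ in $(\Xo,d_s^+)$ has volume at least $cr^{2q/(q-1)}$.
\end{lemma}

\pf Let $F=\log(\Omega_X/\Omega)$, which is bounded below by (\ref{forms}). For $0<\lambda\le1/2$, the function
$$(1-\lambda)\vp^++\lambda\varrho-\vp_T-sF-Ls$$
attains its maximum on $\Xo\times[0,\bar s]$. Suppose this happens at a time $s>0$. There, by (\ref{tsuji}) and (\ref{basic}),
$$(1-\lambda)\omega^+\le\omega_T+\frac sT(\chi-\omega_X)\le C\omega_T .$$
Since $\omega_T^n\le C\Omega_X$, this gives $\partial_s\vp^+\le F+C$. But also $(1-\lambda)\partial_s\vp^+\ge F+L$, which is impossible for a large uniform $L$. So the maximum occurs at $s=0$, and letting $\lambda\to0$ yields
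\begin{equation}\label{super}
\vp^+(s)-\vp_T\le s(F+L).
\end{equation}

Fix $s$, and let $\omega_N$ be as in Lemma \ref{converge}, with $\ep=1/N$. By Lemma \ref{barrier}, $\omega_N^n\le C_s\omega_W^n$ on $W$. By Lemma \ref{barrier}(iii), Lemma \ref{converge} and (\ref{super}), on any compact subset of $\Xo$ we have $\omega_N^n\le C\Omega_X$ for large $N$, with $C$ uniform. Hence $\|\omega_N^n/\omega_W^n\|_{L^2}\le C$ for large $N$, and (\ref{sob}) holds for $\omega_N$ with uniform constants. By the Bedford-Taylor convergence theorem, $\omega^+(s)^n\le C\Omega_X$, and (\ref{sob}) holds for $\omega^+(s)$ and Lipschitz functions with compact support in $\Xo$.

The cut-off functions $\zeta_j=(1+\varrho/j)_+$ satisfy $\ddb\zeta_j\ge-Cj^{-1}\omega_W$. Thus, with $\omega=\omega^+(s)$,
$$\int_{\Xo} i\partial\zeta_j\wedge\bar\partial\zeta_j\wedge\omega^{n-1}=\int_{\Xo}(1-\zeta_j)\,\ddb\zeta_j\wedge\omega^{n-1}\le\frac Cj\int_{\Xo}\omega_W\wedge\omega^{n-1}\longrightarrow0.$$
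So (\ref{sob}) extends to bounded Lipschitz functions on $(\Xo,d_s^+)$. Apply it to $(r-d_s^+(z,\cdot))_+$. The volume $V(r)$ of the ball centered at $z\in\Xo$ then satisfies $r^2V(r/2)^{1/q}\le CV(r)$. Since $V(r)$ has Euclidean order as $r\to0$, iteration gives the stated lower bound. \done

\noindent{\em Proof of Theorem \ref{right}. } The total volume is bounded and $\Xo$ is connected. So by Lemma \ref{volume}, the spaces $(\Xo,d^+_s)$ are totally bounded, with uniformly bounded diameter.

In view of Lemma \ref{lower}, it suffices to exclude the existence of times $\tau_j\downarrow0$ and points $x_j,y_j\in\Xo$ with $d^+_{\tau_j}(x_j,y_j)\ge d_T(x_j,y_j)+\delta$, for some fixed $\delta>0$. Let $w_j=d^+_{\tau_j}(x_j,\cdot)$. These functions are uniformly bounded and satisfy $i\partial w_j\wedge\bar\partial w_j\le\omega^+(\tau_j)$, and $\omega^+(\tau_j)\to\omega_T$ weakly on $\Xo$. Thus they are bounded in $W^{1,2}_{loc}(\Xo)$. A subsequence converges in $L^1(\Omega_X)$ to a function $w$ with $i\partial w\wedge\bar\partial w\le\omega_T$. So $w$ is $1$-Lipschitz for $d_T$.

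Fix $r\le1$. By Lemma \ref{volume}, the $d^+_{\tau_j}$-ball of radius $r$ about any $z\in\Xo$ has $\Omega_X$-measure at least $cr^{2q/(q-1)}$. For large $j$, independent of $z$, it therefore contains a point $z'$ with $|w_j(z')-w(z')|\le r$. By Lemma \ref{lower}, $d_T(z,z')\le2r$. Hence $|w_j(z)-w(z)|\le4r$, and $w_j\to w$ uniformly on $\Xo$. It follows that
$$d^+_{\tau_j}(x_j,y_j)=w_j(y_j)-w_j(x_j)\le d_T(x_j,y_j)+o(1),$$
which is a contradiction. \done

\section{Applications}

\noindent{\em Proof of Theorem \ref{main}. } Each $M_t$ is the completion of $(\Xo,d_t)$. It is compact by Theorem \ref{left} for $t=T$, and by Lemma \ref{volume} for $T<t\le T+\bar s$. By Theorems \ref{left} and \ref{right}, the distortion of the identity map of $\Xo$, from $d_t$ to $d_T$, tends to zero as $t\to T$. This gives the Gromov-Hausdorff continuity.

The potentials converge locally uniformly on $\Xo$ from both sides, so $\omega(t)^n\to\omega_T^n$ weakly on $\Xo$. No mass escapes from $\Xo$, because $\omega(t)^n\le C\Omega_X$ on both sides of $T$. Hence the measures converge as well. \done

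When $X^+$ is smooth, $\omega(t)$ is a smooth K\"ahler-Ricci flow on $X^+$ for $t>T$, and the conclusion concerns smooth flows only. The next statement extends the theorem of Song and Weinkove \cite{SW1} from blow-ups of points to blow-ups of arbitrary smooth centers, and to flips.

\begin{corollary}
Suppose that $\pi$ is the blow-up of a compact K\"ahler manifold along a submanifold, or a small contraction whose flip is smooth. Then the Riemannian manifolds $(X,\omega(t))$ as $t\uparrow T$, and $(X^+,\omega(t))$ as $t\downarrow T$, converge in the Gromov-Hausdorff sense to the same metric space. This space is the completion of $(\Xo,\omega_T)$, and it is homeomorphic to $Y$.
\end{corollary}

\end{document}
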